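\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\te}{\otimes}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Tor}{Tor}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Duality for nuclear $C^*$-algebras]{K-Theoretic Duality for Nuclear $C^*$-Algebras:\\ the K\"unneth Formula Implies the UCT}
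\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every separable nuclear $C^*$-algebra is shown to have a Spanier--Whitehead dual in the form of an inverse sequence of $C^*$-algebras. It follows that such an algebra satisfies the Universal Coefficient Theorem if and only if it satisfies the K\"unneth formula, and that a single tensor product suffices to test this. It also follows that Kirchberg algebras are classified by K-theory with coefficients, with no UCT hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove that, for separable nuclear $C^*$-algebras, the K\"unneth formula is equivalent to the Universal Coefficient Theorem (UCT). The first is a statement about K-theory and the second is a statement about KK-theory. We pass from one to the other by a noncommutative form of Spanier--Whitehead duality.

We begin with the two properties. A separable $C^*$-algebra $A$ satisfies the \emph{UCT} if it is KK-equivalent to a commutative algebra. This is the case exactly when $KK(A,\cdot)$ is given by the Rosenberg--Schochet sequence \cite{RS}, \cite[23.10.5]{Bla}. It satisfies the \emph{K\"unneth formula} if, for every separable $B$, the external product fits into an exact sequence
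\[
0\to K_*(A)\te K_*(B)\to K_*(A\te B)\to \Tor(K_*(A),K_*(B))\to 0 .
\]
All tensor products of $C^*$-algebras are spatial. The UCT implies the K\"unneth formula \cite{Sch,RS}. The converse is false for exact algebras, as we recall in Section \ref{sec:remarks}. For nuclear algebras it has, to our knowledge, been open. This is the case of most interest, since it is a central open problem whether all separable nuclear algebras satisfy the UCT \cite{STW}.

\begin{theorem}\label{thm:uct}
There is a separable $C^*$-algebra $\cN$ with $K_*(\cN)=0$ such that the following are equivalent for every separable nuclear $C^*$-algebra $A$.
\begin{enumerate}
\item $A$ satisfies the UCT.
\item $A$ satisfies the K\"unneth formula.
\item $K_*(A\te \cN)=0$.
\end{enumerate}
\end{theorem}

To see why duality is relevant, recall that Alexander duality identifies the homology of a compact subset of a sphere with the cohomology of its complement. Kaminker, Putnam and Whittaker \cite{KPW} proved a noncommutative version for the stable and unstable Ruelle algebras of a Smale space. In their formulation, a dual of $A$ is an algebra $\D$ with a class $\delta\in K_*(A\te\D)$, and the product with $\delta$ identifies $KK(A,D)$ with $K_*(D\te\D)$. In particular, $KK(A,A)$ becomes the K-theory of a tensor product, which is what the K\"unneth formula controls.

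Most nuclear algebras have no dual in this sense, because in the presence of the UCT a dual forces the K-groups to be finitely generated \cite[Section 4.4]{KPW}. The same happens in topology. The complement of a general compact set is not a finite complex, and one has to exhaust it by compact pieces. We do this for an arbitrary separable nuclear algebra $A$. Given a dense sequence $(a_j)$ in its unit ball, we take the complement of $A$ to consist of the tuples of operators $y$ for which
\[
\delta=1-\sum_j a_j\te y_j
\]
is invertible. Bounding $y$ and $\delta^{-1}$ gives separable $C^*$-algebras $\D_1\leftarrow\D_2\leftarrow\cdots$, whose inverse limit we denote by $\D(A)$. The main result says that this is a dual of $A$.

\begin{theorem}\label{thm:main}
Let $A$ and $D$ be separable nuclear $C^*$-algebras. The product with $\delta$ is an isomorphism
\[
KK(A,D)\longrightarrow RK_1(D\te\D(A)).
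\]
Consequently there is an exact sequence
\[
0\to{\varprojlim}^1 K_0(D\te\D_k)\to KK(A,D)\to\varprojlim K_1(D\te\D_k)\to0 .
\]
\end{theorem}

Here $RK_1$ is K-theory for inverse limits, which is defined in Section \ref{sec:dual}. The algebras $\D_k$ depend on $A$ but not on $D$. A second consequence concerns classification.

\begin{theorem}\label{thm:class}
Let $A$ and $D$ be separable nuclear $C^*$-algebras. Every natural transformation $K_0(A\te\cdot)\to K_0(D\te\cdot)$ of functors from separable $C^*$-algebras to abelian groups is induced by a class in $KK(A,D)$. A class is invertible if and only if the transformation it induces is an isomorphism. In particular, two unital Kirchberg algebras are isomorphic if and only if there is an isomorphism of these functors which preserves the class of the unit.
\end{theorem}

Let us place these results among earlier ones. For compact subsets of the plane, the model for Theorem \ref{thm:main} is the theorem of Brown, Douglas and Fillmore that an essentially normal operator $T$ is classified by its essential spectrum and the indices of $T-\lambda$ \cite{BDF}. Compact metric spaces were treated in \cite{KKS}. Paschke \cite{Pas} described $KK(A,D)$, for $D=\C$, as the K-theory of a relative commutant, but the commutants that arise for other $D$ are not tensor products with $D$. Kaminker and Schochet \cite{KS} constructed duals for UCT algebras with finitely generated K-theory. Willett and Yu \cite{WY1} obtained a Milnor sequence for $KK$ whose terms are controlled KK-groups. What is new in Theorem \ref{thm:main} is that the terms are ordinary K-groups of tensor products, and that no UCT is assumed. An algebraic counterpart is Efimov's rigidity theorem for localizing motives \cite{Ef}, which we do not use.

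Permanence properties for the K\"unneth formula \cite{CEO,OY,Wi} and for the UCT \cite{Da,WY2} have so far needed separate proofs. By Theorem \ref{thm:uct}, each result of the first kind gives one of the second kind for nuclear algebras. Theorem \ref{thm:class} may be compared with the multicoefficient theorem of Dadarlat and Loring \cite{DL}, which assumes the UCT and uses only commutative coefficients.

We take from \cite{KPW} the strategy of computing KK-theory on a complementary algebra, and also the division of the work: the class $\delta$ comes from transversality alone, while its inverse comes from contraction. There is no dynamical system here, so the contraction has to be produced. We show that transversality to the whole complement implies strict contraction in a suitable adapted metric. The other ingredients are credited where they appear.

The paper is organized as follows. Section \ref{sec:pencils} introduces linear pencils, and Section \ref{sec:algebras} constructs the algebras $\D_k$. In Section \ref{sec:dual} we define the duality map and deduce Theorems \ref{thm:uct} and \ref{thm:class} from Theorem \ref{thm:main}. Section \ref{sec:inverse} turns invertible elements over $\D_k$ into approximate representations of $A$. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proof}, and Section \ref{sec:remarks} contains remarks and questions.

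\section{Linear pencils}\label{sec:pencils}

We write $A^+$ for $A$ with a new unit adjoined, $S$ for suspension, and $\odot$ for the algebraic tensor product. The algebra of compact operators on $\ell^2$ is $\K$, and $e\in\K$ is a fixed rank one projection. The notation $P>0$ means that $P$ is positive and invertible.

Fix a separable nuclear $C^*$-algebra $A$ and a dense sequence $a=(a_1,a_2,\dots)$ in its unit ball. Let $M$ and $N$ be unital $C^*$-algebras. For a sequence $c$ in $M$ and a tuple $y\in N^k$, put
\[
L(c,y)=1-\sum_{j=1}^k c_j\te y_j\in M\te N .
\]

\begin{definition}
We say that $c$ and $y$ are \emph{transverse} if $L(c,y)$ is invertible. A tuple $y\in N^k$ is \emph{$k$-admissible} if $\|y_j\|\le k$ for all $j$, and $L(a,y)$ has an inverse of norm at most $k$ in $A^+\te N$.
\end{definition}

The simplest example explains the terminology. An operator $y$ is transverse to the coordinate function on the circle exactly when its spectrum misses the circle, that is, when $y$ is hyperbolic.

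By a \emph{polynomial} we mean a square matrix of noncommutative polynomials in $x_1,x_2,\dots$ without constant term. No adjoints occur. The next lemma supplies admissible tuples which test a given polynomial.

\begin{lemma}\label{lem:test}
Let $f$ be an $m\times m$ polynomial with $\|f(a)\|<1$. There are integers $l$ and $k(f)$ such that $f$ involves only $x_1,\dots,x_{k(f)}$ and the following holds for $k\ge k(f)$. For every unital $N$ and every contraction $Q\in M_m(N)$ there is a $k$-admissible tuple $y$ in $M_l(N)$ such that, for any sequence $c$ in any unital $M$, the element $L(c,y)$ is invertible if and only if $1-Qf(c)$ is invertible in $M_m(M\te N)$.
\end{lemma}

\begin{proof}
We can write
\[
f(x)=\gamma\,T(x)^{-1}\beta(x),\qquad T(x)=1-\sum_j x_j\nu_j,\qquad \beta(x)=\sum_j x_j\beta_j ,
\]
where $\gamma,\nu_j,\beta_j$ are scalar matrices and the $\nu_j$ are strictly upper triangular of size $l$. For a monomial $x_{j_1}\cdots x_{j_d}$, put $-x_{j_1},\dots,-x_{j_{d-1}}$ on the superdiagonal of $T$, put $x_{j_d}$ in the last row of $\beta$, and let $\gamma$ select the first row. The general case follows by taking direct sums.

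Set $y_j=\nu_j+\beta_jQ\gamma$. With $X=T(c)^{-1}\beta(c)$ and $Y=Q\gamma$ we have
\[
L(c,y)=T(c)(1-XY),\qquad YX=Qf(c).
\]
The element $1-XY$ is invertible if and only if $1-YX$ is, and then
\[
(1-XY)^{-1}=1+X(1-YX)^{-1}Y .
\]
For $c=a$ we have $\|(1-YX)^{-1}\|\le(1-\|f(a)\|)^{-1}$. Hence $\|y_j\|$ and $\|L(a,y)^{-1}\|$ are bounded independently of $N$ and $Q$. Take $k(f)$ at least as large as these bounds and as the indices occurring in $f$.
\end{proof}

List as $q_1,q_2,\dots$ all $1\times1$ polynomials $q$ with coefficients in $\mathbb{Q}+i\mathbb{Q}$ and $\|q(a)\|<1$. Put $f^{(m)}=\mathrm{diag}(0,q_1,\dots,q_m)$, and note that we may take $k(f^{(0)})=1$. Let $f_k=f^{(m)}$ for the largest $m\le k$ with $k(f^{(m)})\le k$. Then $k(f_k)\le k$, each $f_k$ is a diagonal block of $f_{k+1}$, and every $q_i$ occurs in $f_k$ for large $k$.

\begin{lemma}\label{lem:hom}
Let $c$ be a sequence in a $C^*$-algebra $M$ with $\|q_i(c)\|\le1$ for all $i$. Then $a_j\mapsto c_j$ extends to a $*$-homomorphism $A\to M$.
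\end{lemma}

\begin{proof}
By scaling and continuity, $\|q(c)\|\le\|q(a)\|$ for all $1\times 1$ polynomials $q$. So the assignment extends to a contractive homomorphism on $A$. A contractive homomorphism between $C^*$-algebras preserves adjoints \cite[A.5.8]{BLM}.
\end{proof}

\section{$C^*$-algebras}\label{sec:algebras}

Admissibility is preserved by unital $*$-homomorphisms, by direct sums of tuples of operators, and by passing to the unital $C^*$-algebra which the tuple generates. Taking the direct sum of all $k$-admissible tuples on $\ell^2$ therefore gives a universal one.

\begin{definition}
Let $B_k$ be the universal unital $C^*$-algebra generated by a $k$-admissible tuple $y=(y_1,\dots,y_k)$. The zero tuple is admissible and defines a character $\chi$ of $B_k$. We put $\D_k=\ker\chi$.
\end{definition}

These algebras are separable, and $\D_k$ is the $C^*$-algebra generated by the $y_j$. Setting $y_{k+1}=0$ defines surjections $r:B_{k+1}\to B_k$ and $r:\D_{k+1}\to\D_k$. We use the same letter for a homomorphism and for its tensor products with identity maps. For the universal tuple we write $L_k(c)=L(c,y)$, so that $r(L_{k+1}(c))=L_k(c)$. In particular, the invertible elements
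\[
\delta_k=L_k(a)\in 1+A\te\D_k
\]
satisfy $r(\delta_{k+1})=\delta_k$.

Fix a faithful unital representation $\pi$ of $A^+$ on a separable Hilbert space $H$ which contains a unit vector $\xi_0$ with $\pi(A)\xi_0=0$. Put
\[
\Lambda=L_k(\pi(a))\in B(H)\te B_k .
\]
The \emph{coefficients} of $\Lambda^{-1}$ are the elements $\xi^*\Lambda^{-1}\eta\in B_k$, for $\xi,\eta\in H$. Note that $1=\xi_0^*\Lambda^{-1}\xi_0$ is one of them. Let $\cR_k$ be the closed subalgebra of $B_k$ generated by the $y_j$ and these coefficients, without taking adjoints. It plays the role of the holomorphic functions on the complement. The property of it that we need is that admissible tuples can be restricted to its invariant subspaces.

\begin{lemma}\label{lem:restrict}
Let $\rho$ be a unital representation of $B_k$ on a Hilbert space $V$, and let $V_0$ be a closed subspace invariant under $\rho(\cR_k)$. Then there is a unital representation of $B_k$ on $V_0$ sending $y_j$ to $\rho(y_j)|_{V_0}$.
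\end{lemma}

\begin{proof}
All coefficients of $\rho(\Lambda)$ and of $\rho(\Lambda)^{-1}$ preserve $V_0$, so both operators preserve $H\te V_0$. The restriction of $\rho(\Lambda)$ therefore has an inverse of norm at most $k$. Since $\pi$ is faithful, the restricted tuple is $k$-admissible.
\end{proof}

Nuclearity enters the analysis through the following standard fact.

\begin{lemma}\label{lem:nuclear}
Let $I$ be a nuclear ideal in a unital $C^*$-algebra $M$. Let $\rho$ and $\rho'$ be commuting unital representations of $M$ and $N$, with $\rho|_I$ nondegenerate. Then $x\te x'\mapsto\rho(x)\rho'(x')$ extends to a representation of $M\te N$.
\end{lemma}

\begin{proof}
By nuclearity the formula defines a nondegenerate representation of $I\te N$. This is an ideal in $M\te N$, and the canonical extension of the representation is given by the same formula.
\end{proof}

\section{Noncommutative duality}\label{sec:dual}

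In this section we define the duality map and derive the consequences of Theorem \ref{thm:main}. All algebras are separable.

\subsection{KK-theory}
We use the following facts, for which \cite{Bla} is a general reference.

\begin{itemize}
\item[(K1)] An extension with nuclear quotient has a completely positive splitting \cite{CE}. It therefore stays exact after tensoring with any algebra, and it gives six-term sequences in both variables of $KK$.
\item[(K2)] If $X$ is nuclear, each $x\in KK(X,Y)$ is the class of an extension
\[
0\to\K\te SY\to C_x\to X\to0 .
\]
After tensoring with $B$, the connecting maps in K-theory are those induced by $x\te1_B$, up to sign. The class $x$ is invertible if $KK(C_x,C_x)=0$. If $Y$ is nuclear, then so is $C_x$.
\item[(K3)] For each $x\in KK(X,Y)=KK(X,\K\te Y)$ there is an extension $0\to\K\te Y\xrightarrow{j}Y'\to X\to0$ with two $*$-homomorphic sections $\phi_0,\phi_1$ such that $j_*x=[\phi_0]-[\phi_1]$. Also, $x$ is a product of classes of $*$-homomorphisms and inverses of such classes \cite{Cu}.
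\item[(K4)] A homotopy invariant, stable, split exact functor to abelian groups factors uniquely through $KK$ \cite{Hig}. By (K3), natural transformations between such functors commute with the action of $KK$.
\item[(K5)] For every $Y$ there are a commutative algebra $Y_0$ and a class in $KK(Y_0,Y)$ which induces an isomorphism on K-theory. Commutative algebras satisfy the K\"unneth formula \cite{RS,Sch}.
\end{itemize}

\subsection{The duality class}
Let $G_k(D)$ be the group of invertible elements in $1+\K\te D\te\D_k$, and put $G(D)=\varprojlim G_k(D)$. Invertible elements of $1+D\te\D_k$ are regarded as elements of $G_k(D)$ by means of $e$.

\begin{definition}
We put $RK_1(D\te\D(A))=\pi_0G(D)$, and abbreviate this group to $F(D)$.
\end{definition}

The notation is that of representable K-theory \cite{Ph1}, but we need only the following. The usual rotation homotopies do not depend on $k$, so $F(D)$ is abelian. The maps $r:G_{k+1}(D)\to G_k(D)$ come from surjections of $C^*$-algebras, so they are Serre fibrations. The Milnor sequence of a tower of fibrations \cite[IX.3]{BK} is then a natural exact sequence
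\begin{equation}\label{eq:milnor}
0\to{\varprojlim}^1K_0(D\te\D_k)\to F(D)\to\varprojlim K_1(D\te\D_k)\to0 .
\end{equation}
By the five lemma, $F$ is homotopy invariant, stable and split exact. So $KK$ acts on it, by (K4).

\begin{definition}
The \emph{duality class} is the class $[\delta]\in F(A)$ of $\delta=(\delta_k)\in G(A)$. The \emph{duality map} $KK(A,D)\to F(D)$ is $x\mapsto x_*[\delta]$.
\end{definition}

Theorem \ref{thm:main} asserts that this map is bijective for nuclear $D$. We assume the theorem for the remainder of this section.

\subsection{Consequences of duality}

\begin{prop}\label{prop:detect}
There is a separable $C^*$-algebra $\mathcal{B}$ such that $KK(C,C)=0$ for every separable nuclear $C$ with $K_*(C\te\mathcal{B})=0$.
\end{prop}

\begin{proof}
Fix a countable dense subset $\Sigma$ of the Cuntz algebra $\mathcal{O}_2$. For $b\in\Sigma^k$, let $B(b)$ be the universal unital $C^*$-algebra generated by a $k$-tuple $y$ with $\|y_j\|\le k$ and $\|L(b,y)^{-1}\|\le2k$, the inverse being taken over $\mathcal{O}_2^+$. Let $\D(b)$ be the kernel of the character $y=0$. Define $\mathcal{B}$ to be the direct sum of the $\D(b)$ over all $k$ and $b$.

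Let $C$ be separable and nuclear. Embed it in $\mathcal{O}_2$ \cite{KP}, and form $a$, $B_k$ and $\D_k$ for $A=C$. Given $k$, choose $b\in\Sigma^k$ with $\|a_j-b_j\|\le1/(4k^3)$ for $j\le k$. If $\|y_j\|\le k$, then $\|L(a,y)-L(b,y)\|\le1/(4k)$. Hence
\[
\|L(a,y)^{-1}\|\le k\ \Longrightarrow\ \|L(b,y)^{-1}\|\le2k\ \Longrightarrow\ \|L(a,y)^{-1}\|\le4k .
\]
It follows that the connecting map $\D_{4k}\to\D_k$ factors through $\D(b)$. If $K_*(C\te\mathcal{B})=0$, then $K_*(C\te\D_{4k})\to K_*(C\te\D_k)$ is zero for every $k$. Both outer terms in Theorem \ref{thm:main} vanish, so $KK(C,C)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uct}]
Choose $x'\in KK(\mathcal{B}_0,\mathcal{B})$ as in (K5) and put $\cN=C_{x'}$. Then $K_*(\cN)=0$. We have recalled that (1) implies (2), and clearly (2) implies (3).

Assume (3). Choose $x\in KK(A_0,A)$ as in (K5) and put $C=C_x$. This is a nuclear algebra with $K_*(C)=0$. The K\"unneth formula for the commutative algebras $A_0$ and $\mathcal{B}_0$ gives
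\[
K_*(A_0\te\cN)=0,\qquad K_*(C\te\mathcal{B}_0)=0 .
\]
Tensoring the extension that defines $C$ with $\cN$ and using (3), we get $K_*(C\te\cN)=0$. Tensoring the extension that defines $\cN$ with $C$, we then get $K_*(C\te\mathcal{B})=0$. By Proposition \ref{prop:detect}, $KK(C,C)=0$. Hence $x$ is invertible and $A$ satisfies the UCT.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $\eta$ be a natural transformation. Applying it to suspensions gives a transformation $\eta:K_1(A\te\cdot)\to K_1(D\te\cdot)$. The classes $\eta[\delta_k]$ form an element of $\varprojlim K_1(D\te\D_k)$. By Theorem \ref{thm:main} there is $x\in KK(A,D)$ with $x_*[\delta_k]=\eta[\delta_k]$ for all $k$.

Any class in $K_1(A\te B)$ is represented by an invertible element of $1+A\te M_n(B)$. By density we may take it to be $L(a,y)$ for a tuple $y$ in $M_n(B)$. After zeros are appended, $y$ is $k$-admissible for large $k$. So the class is the image of $[\delta_k]$ under a $*$-homomorphism $\D_k\to M_n(B)$. By naturality, $\eta=x_*$ on $K_1(A\te B)=K_0(A\te SB)$ for all $B$. By (K4) and Bott periodicity, the same holds on $K_0(A\te B)$.

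If $x$ induces an isomorphism of functors, then $K_*(C_x\te B)=0$ for all $B$. Hence $x$ is invertible, by Proposition \ref{prop:detect} and (K2). The converse is clear. The last assertion follows from the Kirchberg--Phillips theorem \cite{Ph2}, by which a KK-equivalence between unital Kirchberg algebras that preserves the class of the unit is induced by an isomorphism.
\end{proof}

The next statement contains Dadarlat's theorem \cite{Da}, in which the subalgebras are assumed to satisfy the UCT.

\begin{cor}
Let $A$ be separable and nuclear. Suppose that every finite subset of $A$ lies arbitrarily close to a $C^*$-subalgebra which satisfies the K\"unneth formula. Then $A$ satisfies the UCT.
\end{cor}

\begin{proof}
Each class in $K_*(A\te\cN)$ comes from $K_*(A'\te\cN)=0$ for one of the subalgebras $A'$.
\end{proof}

\subsection{Duality and the Baum--Connes conjecture}
The Baum--Connes conjecture is a statement about K-theory, and as such it yields the K\"unneth formula for crossed products. The UCT has usually been obtained from the stronger Dirac--dual Dirac method. For nuclear crossed products the conjecture itself is enough.

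\begin{cor}
Let $\Gamma$ be a second countable locally compact group which satisfies the Baum--Connes conjecture with coefficients. Let $\Gamma$ act on a separable algebra $A$ so that $A\rtimes\Gamma_0$ satisfies the K\"unneth formula for every compact subgroup $\Gamma_0$. If $A\rtimes_r\Gamma$ is nuclear, then it satisfies the UCT.
\end{cor}

\begin{proof}
Under these hypotheses $A\rtimes_r\Gamma$ satisfies the K\"unneth formula \cite{CEO}. Now apply Theorem \ref{thm:uct}.
\end{proof}

\section{Approximate representations}\label{sec:inverse}

We first describe the plan. A homomorphism $\phi$ on $A$ gives the invertible pencil $L_k(\phi(a))$, and we must reverse this. Starting from an invertible element over $B_k$, we deform it until it is affine in the $y_j$ and $y_j^*$. We then remove the adjoints, at the cost of introducing elements of $\cR_k$. A second deformation makes the result a pencil $L_k(c)$. Finally, a change of metric makes $c$ satisfy the norm inequalities of $a$. The outline resembles the Atiyah--Bott proof of periodicity \cite{AB}. Each step is carried out relative to an ideal.

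Throughout this section we fix $k$, a unital $C^*$-algebra $M$, and a nuclear ideal $I$ of $M$. Put
\[
\cH=\ell^2\oplus H\oplus H\oplus\cdots,\qquad \cM=B(\cH)\te M,\qquad \cI=\K(\cH)\te I .
\]
Thus $\cI$ is a proper nuclear ideal of $\cM$. Let $\cH_n$ be the sum of the first $n$ summands of $\cH$, and let $\cI_n=\K(\cH_n)\te I$. A sequence $c$ in $\cM$ is \emph{ample} if there is an $n$ such that, for all $j$,
\[
c_j=c_j^{(n)}\oplus\pi(a_j)\oplus\pi(a_j)\oplus\cdots\qquad\text{with } c_j^{(n)}\in B(\cH_n)\te M .
\]
Let $\cG_k(c)$ be the set of invertible elements of $\cM\te B_k$ which lie in $L_k(c)+\cI\te B_k$. Let $\cG_k^0(c)$ be the subset of those which lie in $L_k(c)+\cI\te\D_k$. Both sets depend only on $c$ modulo $\cI$.

The first lemma is a form of Higman's linearization \cite{Hgm}.

\begin{lemma}\label{lem:linear}
Let $c$ be ample. Let $W\subset B_k$ be a linear subspace containing $1$, and let $\mathcal{W}$ be the closed algebra generated by $W$ and the coefficients of $\Lambda^{-1}$. Then every $g\in\cG_k(c)$ which lies in $L_k(c)+\cI\te\mathcal{W}$ can be joined in $\cG_k(c)$ to an element of $L_k(c)+\cI_{n'}\odot W$, for some $n'$.
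\end{lemma}

\begin{proof}
The unit belongs to $W$ and is also a coefficient. So every word in the generators of $\mathcal{W}$ can be written as $w_0s_1w_1\cdots s_mw_m$, with $m\ge1$, $w_i\in W$ and $s_i=\xi_i^*\Lambda^{-1}\eta_i$. After a small perturbation we may assume that $g-L_k(c)$ is a finite sum of terms
\[
\zeta\zeta'^*\te d_0d_1\cdots d_m\te w_0s_1w_1\cdots s_mw_m ,
\]
where $d_i\in I$ and $\zeta,\zeta'\in\cH_n$. We take $n$ as in the definition of ampleness. Such a term equals $u_0\Lambda^{-1}u_1\cdots\Lambda^{-1}u_m$, where
\[
u_i=\eta_i\xi_{i+1}^*\te d_i\te w_i,\qquad \eta_0=\zeta,\quad \xi_{m+1}=\zeta' .
\]
Let $T$ be the $m\times m$ matrix with $\Lambda$ on the diagonal and $-u_1,\dots,-u_{m-1}$ on the superdiagonal. The term is then $uT^{-1}v$, where $u$ is the row $(u_0,0,\dots,0)$ and $v$ is the column $(0,\dots,0,u_m)$.

Taking the direct sum of the matrices $T$ over all the terms, we obtain
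\[
g=(g_0+uT^{-1}v)\oplus\Lambda\oplus\Lambda\oplus\cdots,\qquad g_0=L_k(c^{(n)}).
\]
Let $T$ act on finitely many of the copies of $H$ that follow $\cH_n$. Let $T_t$ be the matrix obtained by multiplying its off-diagonal entries by $t$. Consider
\[
\begin{pmatrix}1&-tuT^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}g_0+uT^{-1}v&0\\0&T_t\end{pmatrix}
\begin{pmatrix}1&0\\tT^{-1}v&1\end{pmatrix},\qquad 0\le t\le1,
\]
extended by $\Lambda$ on the remaining copies of $H$. This is a path in $\cG_k(c)$ starting at $g$. At $t=1$ the product is $\left(\begin{smallmatrix}g_0&-u\\ v&T\end{smallmatrix}\right)$, which has the required form.
\end{proof}

The next two lemmas use the same consequence of the Hahn--Banach theorem. If a real linear space of self-adjoint elements in a unital $C^*$-algebra contains no element $P>0$, then some state vanishes on it.

We now remove the adjoints. This step is a noncommutative analog of the Arens--Royden theorem, which deforms continuous invertible functions to holomorphic ones (see \cite{Tay}). The use of families of operators closed under restriction is borrowed from Agler's model theory \cite{Ag}.

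\begin{lemma}\label{lem:holo}
Let $h\in\cG_k(c)$ lie in $L_k(c)+\cI\odot\spn\{1,y_j,y_j^*\}$. Then $h$ can be joined in $\cG_k(c)$ to an element of $L_k(c)+\cI\te\cR_k$.
\end{lemma}

\begin{proof}
Write $L=L_k(c)$. We claim that $\Real(b^*h)>0$ for some $b\in\R L+\cI\te\cR_k$. If not, there is a state $\omega$ on $\cM\te B_k$ with
\begin{equation}\label{eq:state}
\Real\omega(L^*h)=0,\qquad \omega(b^*h)=0\quad\text{for all } b\in\cI\te\cR_k .
\end{equation}
Let $(\rho,V,v)$ be its GNS representation. Let $\Pi$ be the projection onto the closed span of $\rho(\cI\te1)V$. It commutes with $\rho(\cM\te B_k)$, and it is the strong limit of the image of an approximate unit of $\cI$. Put
\[
V_0=\overline{\rho(\cI\te\cR_k)v}\subset\Pi V .
\]
Then $\Pi v\in V_0$. By \eqref{eq:state}, the vector $\rho(h)\Pi v=\Pi\rho(h)v$ is orthogonal to $V_0$.

The subspace $V_0$ reduces $\rho(\cM\te1)$ and is invariant under $\rho(1\te\cR_k)$. By Lemma \ref{lem:restrict}, the restrictions of the operators $\rho(1\te y_j)$ define a new representation of $B_k$ on $V_0$. These restrictions commute with the $*$-algebra $\rho(\cM\te1)|_{V_0}$, and hence so do their adjoints. The ideal $\cI$ acts nondegenerately on $V_0$. Lemma \ref{lem:nuclear} therefore gives a unital representation $\rho_0$ of $\cM\te B_k$ on $V_0$.

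Since $h$ is affine in the $y_j$ and $y_j^*$, the operator $\rho_0(h)$ is the compression of $\rho(h)$ to $V_0$. Thus $\rho_0(h)\Pi v=0$. As $h$ is invertible, $\Pi v=0$. So $\omega$ vanishes on the ideal $\cI\te B_k$, which contains $h-L$. Now \eqref{eq:state} gives $\omega(h^*h)=0$, which contradicts the invertibility of $h$. This proves the claim.

Write $b=\lambda L+b'$ with $b'\in\cI\te\cR_k$. Modulo the proper ideal $\cI\te B_k$ we have $\Real(b^*h)=\lambda h^*h$, so $\lambda>0$. We may therefore assume $\lambda=1$. An element whose real part is $>0$ is invertible, so $b^*h$ and $b$ are invertible. Finally,
\[
\Real\big(b^*((1-t)b+th)\big)>0\qquad(0\le t\le1),
\]
so the segment from $b$ to $h$ lies in $\cG_k(c)$.
\end{proof}

A hyperbolic map becomes a strict contraction on its stable sets once the metric is suitably adapted. The next lemma constructs the adapted metric in our setting. Its ancestors are Rota's similarity theorem \cite{Ro} and the scaled small gain theorem of control theory \cite{Sha}.

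\begin{lemma}\label{lem:metric}
Let $c$ be a sequence in $\cM$ such that $L_k(c)$ is invertible and $f_k(c)$ has norm less than $1$ modulo $\cI$. Then there is $s>0$ in $1+\cI$ with $\|f_k(scs^{-1})\|<1$.
\end{lemma}

\begin{proof}
Put $X=f_k(c)\in M_m(\cM)$, and regard $\cM$ as the scalar diagonal matrices in $M_m(\cM)$. It is enough to find a self-adjoint $P\in\R1+\cI$ with
\[
P>0\qquad\text{and}\qquad P-X^*PX>0 .
\]
Indeed, we can then rescale so that $P\in1+\cI$, and $s=P^{1/2}$ satisfies $\|sXs^{-1}\|<1$.

If there is no such $P$, there is a state $(\omega,\omega')$ on $M_m(\cM)\oplus\cM$ with
\begin{equation}\label{eq:state2}
\omega(X^*PX)=\omega(P)+\omega'(P)\qquad\text{for all self-adjoint } P\in\R1+\cI .
\end{equation}
Taking $P=1$ gives $\omega(X^*X)=1$. The GNS representation of $\omega$ is the amplification to $V^m$ of a representation of $\cM$ on a space $V$. We suppress it from the notation, and let $v\in V^m$ be the cyclic vector. Let $\Pi$ be the projection onto the closed span of $\cI V$, and let $N$ be the commutant of $\cM$ on $\Pi V$.

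Taking $P=d^*d$ in \eqref{eq:state2} gives $\|dv\|\le\|dXv\|$ for $d\in\cI$. So $dXv\mapsto dv$ defines a contraction on the closure of $\cI Xv$. Extend it by zero to a contraction $Q$ on $(\Pi V)^m$. It commutes with the diagonal action of $\cM$, so $Q\in M_m(N)$. Letting $d$ run through an approximate unit, we obtain
\[
(1-QX)\Pi v=0 .
\]

Suppose that $\Pi v\neq0$. Since $k\ge k(f_k)$, Lemma \ref{lem:test} attaches to $Q$ a $k$-admissible tuple, and so a unital $*$-homomorphism $B_k\to M_l(N)$. The image of $L_k(c)$ under it is invertible. By the same lemma, $1-QX$ is invertible in $M_m(\cM\te N)$. By Lemma \ref{lem:nuclear} it acts invertibly on $(\Pi V)^m$, which is a contradiction.

Hence $\Pi v=0$, and $\omega$ factors through $M_m(\cM/\cI)$. The hypothesis on $f_k(c)$ now gives $\omega(X^*X)<1$. This contradicts $\omega(X^*X)=1$.
\end{proof}

\begin{prop}\label{prop:key}
Let $c$ be ample, and suppose that $f_k(c)$ has norm less than $1$ modulo $\cI$. For every $g\in\cG_k^0(c)$ there is an ample sequence $c'$, congruent to $c$ modulo $\cI$, such that $\|f_k(c')\|<1$ and $g$ can be joined to $L_k(c')$ in $\cG_k^0(c)$.
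\end{prop}

\begin{proof}
Apply Lemma \ref{lem:linear} with $W=\spn\{1,y_j,y_j^*\}$, for which $\mathcal{W}=B_k$. Then apply Lemma \ref{lem:holo}. Then apply Lemma \ref{lem:linear} with $W=\spn\{1,y_j\}$, for which $\mathcal{W}=\cR_k$. We obtain a path in $\cG_k(c)$ from $g$ to an element
\[
b_0\te1-\sum_{j=1}^k b_j\te y_j,\qquad b_0\in1+\cI_n,\quad b_j\in c_j+\cI_n .
\]
The map $h\mapsto(\chi(h)^{-1}\te1)h$ retracts $\cG_k(c)$ onto $\cG_k^0(c)$. Applying it, we join $g$ in $\cG_k^0(c)$ to $L_k(c'')$, where $c''_j=b_0^{-1}b_j$ for $j\le k$ and $c''_j=c_j$ for $j>k$. The sequence $c''$ is ample and congruent to $c$.

Take $s$ from Lemma \ref{lem:metric} for $c''$. The conclusion of that lemma is an open condition, so we may assume that $s\in1+\cI_{n'}$ for some $n'$. Then $c'=sc''s^{-1}$ is ample, and $t\mapsto L_k(s^tc''s^{-t})$ completes the path.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

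Both injectivity and surjectivity of the duality map will follow from a lifting statement. It says that an extension of $A$ splits in KK-theory as soon as $\delta$ lifts.

\begin{prop}\label{prop:lift}
Let $p:E\to A$ be a surjection of separable nuclear $C^*$-algebras, and let $g\in G(E)$ satisfy $p(g)=\delta$. Then there is $w\in KK(A,E)$ with $p_*w=1_A$ and $w_*[\delta]=[g]$.
\end{prop}

\begin{proof}
The proof has four parts. We add a trivial extension, construct a path of approximate liftings of $a$, obtain $w$ from this path, and compute $w_*[\delta]$.

\smallskip
\emph{Step 1.} Use the notation of Section \ref{sec:inverse} with $M=E^+$ and $I=\ker p$. Let $\sigma=0\oplus\pi\oplus\pi\oplus\cdots$, a representation of $A$ on $\cH$. Regard $e$ as acting on the first summand of $\cH$, and define a $*$-homomorphism
\[
\iota:E\to\cM,\qquad \iota(x)=e\te x+\sigma(p(x))\te1 .
\]
The algebra $E'=\iota(E)+\cI$ is an extension of $A$ by $\cI$, and its quotient map $p'$ satisfies $p'\iota=p$. On $I$ the map $\iota$ is a corner embedding. By (K1) and the five lemma, $\iota:E\to E'$ is a KK-equivalence.

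Choose lifts $\tilde a_j\in E$ of the $a_j$. The sequence $c^0=\iota(\tilde a)$ is ample, and $f_k(c^0)$ has norm $\|f_k(a)\|<1$ modulo $\cI$. Write $\cG^0_k=\cG^0_k(c^0)$, and put
\[
\hat g_k=g_k\oplus\Lambda\oplus\Lambda\oplus\cdots .
\]
Since $p(g_k)=\delta_k$, exactness in (K1) shows that $\hat g_k\in\cG_k^0\subset1+E'\te\D_k$. These elements are compatible with $r$, so they define $\hat g\in G(E')$.

We claim that $[\hat g]=\iota_*[g]$. As elements of $G_k(E')$, both $\hat g_k$ and $\iota(g_k)$ are operators on $\ell^2\te\cH$ with coefficients in $E^+\te B_k$. They agree off the summand $\ell^2\te\ell^2$, and on that summand they are conjugate by the flip. Join the flip to $1$ by unitaries which fix the symmetric tensors. Conjugation by these unitaries fixes $e\te e$, so it changes $\iota(g_k)$ only by elements of $\K\te\cI\te\D_k$. This gives a path in $G(E')$ and proves the claim. It therefore suffices to find $w\in KK(A,E')$ with $p'_*w=1_A$ and $w_*[\delta]=[\hat g]$.

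\smallskip
\emph{Step 2.} For each $k\ge 1$, Proposition \ref{prop:key} gives an ample sequence $c^k$ congruent to $c^0$ with $\|f_k(c^k)\|<1$, and a path $\gamma_k$ in $\cG_k^0$ from $\hat g_k$ to $L_k(c^k)$. Let $\alpha_k$ be the reverse of $\gamma_k$ followed by $r(\gamma_{k+1})$. It is a path in $\cG_k^0$ from $L_k(c^k)$ to $L_k(c^{k+1})$.

Apply Proposition \ref{prop:key} again, this time to the algebra $C([0,1],E^+)$ and its ideal $C_0((0,1),I)$. For $c$ take the segment from $c^k$ to $c^{k+1}$, and for $g$ take $\alpha_k$. The relevant quotient norm is the maximum of $\|f_k(c^k)\|$, $\|f_k(c^{k+1})\|$ and $\|f_k(a)\|$. This is less than $1$, because $f_k$ is a diagonal block of $f_{k+1}$. We obtain a new path from $c^k$ to $c^{k+1}$, which we parametrize by $[k,k+1]$.

Concatenate these paths, and use the constant value $c^1$ on $[0,1]$. The result is a sequence of continuous functions $c_j:[0,\infty)\to E'$ such that
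\begin{enumerate}
\item[(a)] $p'(c_j(t))=a_j$ for all $t$;
\item[(b)] $\|f_k(c(t))\|<1$ and $L_k(c(t))\in\cG_k^0$ for $t\ge k$;
\item[(c)] the path $L_k(c(t))$, $k\le t\le k+1$, is homotopic to $\alpha_k$ in $\cG_k^0$ with fixed endpoints.
\end{enumerate}

\smallskip
\emph{Step 3.} The polynomial $x_j/2$ is one of the $q_i$, so each $c_j$ is bounded, by (b). By (b) and Lemma \ref{lem:hom} there is a $*$-homomorphism
\[
\Phi:A\to C_b([0,\infty),E')/C_0([0,\infty),E'),\qquad\Phi(a_j)=[c_j].
\]
Let $Z\subset C_b([0,\infty),E')$ be the $C^*$-algebra generated by the $c_j$ and $C_0([0,\infty),\cI)$. For $z\in Z$, the element $\kappa(z)=p'(z(t))$ does not depend on $t$, by (a). This defines a surjection $\kappa:Z\to A$.

The class of $z$ modulo $C_0([0,\infty),E')$ is $\Phi(\kappa(z))$, since this holds on generators. Hence $\ker\kappa=C_0([0,\infty),\cI)$, which is contractible. By (K1), $\kappa$ is a KK-equivalence. Let $\varepsilon:Z\to E'$ be evaluation at $0$, and put
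\[
w=[\kappa]^{-1}\te_Z[\varepsilon]\in KK(A,E').
\]
Since $p'\varepsilon=\kappa$, we have $p'_*w=1_A$.

\smallskip
\emph{Step 4.} It remains to find $z\in G(Z)$ with $\kappa(z)=\delta$ and $\varepsilon(z)=\hat g$. Define
\[
z_k(t)=\begin{cases}\gamma_k(t/k),&0\le t\le k,\\ L_k(c(t)),&t\ge k.\end{cases}
\]
This differs from $t\mapsto L_k(c(t))$ by a compactly supported function with values in $\cI\te\D_k$. So $z_k\in1+Z\te\D_k$, with $\kappa(z_k)=\delta_k$ and $\varepsilon(z_k)=\hat g_k$. Every irreducible representation of $(Z\te\D_k)^+$ factors through $\kappa$ or through evaluation at some $t$. Hence $z_k$ is invertible.

The functions $z_k$ and $r(z_{k+1})$ agree at $0$ and on $[k+1,\infty)$. By (c), their restrictions to $[0,k+1]$ are homotopic in $\cG_k^0$ with fixed endpoints. Let $U_k$ be the identity component of the group of invertible elements in $1+C_0((0,\infty),\cI)\te\D_k$. We have just shown that $r(z_{k+1})^{-1}z_k\in U_k$. Also $r(U_{k+1})=U_k$, because $U_k$ is generated by exponentials. Starting with $v_1=1$, we can therefore choose $v_{k+1}\in U_{k+1}$ with
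\[
r(v_{k+1})=r(z_{k+1})^{-1}z_kv_k .
\]
The sequence $z=(z_kv_k)$ lies in $G(Z)$, and it satisfies $\kappa(z)=\delta$ and $\varepsilon(z)=\hat g$. Thus $w_*[\delta]=[\hat g]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g'\in G(D)$. Apply Proposition \ref{prop:lift} to the projection $A\oplus D\to A$ and to $g=(\delta,g')$. The component $x\in KK(A,D)$ of $w$ satisfies $x_*[\delta]=[g']$. So the duality map is surjective.

Now let $x\in KK(A,D)$ satisfy $x_*[\delta]=0$. Choose $j:\K\te D\to D'$ and $\phi_0,\phi_1:A\to D'$ as in (K3). The algebra $D'$ is separable and nuclear. Since $j_*x=[\phi_0]-[\phi_1]$, there is a path in $G(D')$ from $\phi_0(\delta)$ to $\phi_1(\delta)$. Put
\[
E=\{(b,\xi)\in A\oplus C([0,1],D')\ :\ \xi(0)=\phi_0(b),\ \xi(1)=\phi_1(b)\}.
\]
This is an extension of $A$ by $SD'$, so it is nuclear. Let $p$ be its quotient map. Together with $\delta$, the path defines $g\in G(E)$ with $p(g)=\delta$. By Proposition \ref{prop:lift}, $p$ has a right inverse in KK-theory. The maps $\phi_0p$ and $\phi_1p$ are homotopic, so $[\phi_0]=[\phi_1]$. Thus $j_*x=0$, and $x=0$ by split exactness.

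The duality map is therefore bijective, and the exact sequence is \eqref{eq:milnor}.
\end{proof}

\section{Concluding remarks and questions}\label{sec:remarks}

\subsection{The role of nuclearity}
Nuclearity cannot be weakened to exactness in Theorem \ref{thm:uct}. Let $\Gamma$ be a cocompact lattice in $Sp(n,1)$, $n\ge2$. The exact algebra $C^*_r(\Gamma)$ satisfies the K\"unneth formula, by \cite{Laf} and \cite{CEO}. Skandalis showed that it is not KK-equivalent to a nuclear algebra \cite{Sk}. In our proof the essential use of nuclearity is in Lemmas \ref{lem:holo} and \ref{lem:metric}. In each of them, separation produces a pair of commuting representations, and we need that pair to be continuous for the spatial norm.

\subsection{The UCT problem}
We have not decided whether every separable nuclear algebra satisfies the UCT. By Theorem \ref{thm:uct}, this is now the question of whether $K_*(A\te\cN)$ vanishes for all nuclear $A$, where $\cN$ is one fixed algebra. Our construction gives no reason for $\cN$ to be nuclear. Can it be replaced by a nuclear algebra? If so, the UCT problem would be equivalent to the K\"unneth formula for pairs of Kirchberg algebras.

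\subsection{The second duality class}
For the Ruelle algebras, the inverse of the duality map is the product with a K-homology class $\Delta$, which comes from two representations commuting modulo the compact operators \cite{KPW}. We have inverted the duality map without constructing such a class. It would be interesting to know whether the inverse is always given by K-homology classes on $A_k\te\D_k$, for some inductive system $A_k$ with limit $A$.

\end{document}
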